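\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sG}{\mathsf G}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sN}{\mathsf N}
\newcommand{\sO}{\mathsf O}
\newcommand{\se}{\mathsf e}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
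\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{An Adiabatic Derivation of Superfluid Hydrodynamics\\ from BCS Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: We derive the compressible Euler equations from the time dependent Bogoliubov--de Gennes equation of BCS theory at zero temperature. The density and the interaction are fixed, and the only small parameter is the ratio of the microscopic scale to the macroscopic one. If the densities of mass, momentum and energy converge at time zero to those of a smooth Euler flow without vacuum, we prove that they do so as long as this flow persists, with an explicit rate. The pressure is given by the BCS equation of state. For a standard class of attractive potentials, the result holds in every dimension, at every density and for every coupling strength. No ergodic hypothesis is made. Local equilibrium is maintained by a nonlinear adiabatic mechanism, in which homogeneous BCS states play the role of instantaneous eigenvectors.

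\medskip
\noindent{\bf Keywords}: Bogoliubov--de Gennes equation, hydrodynamic limit, nonlinear adiabatic theory.

\section{Introduction}

In BCS theory with singlet pairing, a Fermi gas in $\R^d$ is described by two operators on $L^2(\R^d)$, a density matrix $\gamma$ and a pair wave function $\alpha$. We study their evolution under the Bogoliubov--de Gennes (BdG) equation
\begin{equation}\label{bdg}
i\eps\partial_t\Gamma=[H,\Gamma],\qquad
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},\qquad
H=\begin{pmatrix}\frac{p^2}2+U(t,\eps x)&\Delta\\ \bar\Delta&-\frac{p^2}2-U(t,\eps x)\end{pmatrix}.
\end{equation}
Here $p=-i\nabla$, the bar denotes complex conjugation, $U$ is an external potential, and $\Delta$ is the operator with kernel $2V(x-y)\alpha(x,y)$. The interaction $V$ does not depend on $\eps$. The states have density of order one and are periodic with period $1/\eps$, so that $X=\eps x$ ranges over $\T^d=\R^d/\Z^d$. Thus $\eps\to0$ is the hydrodynamic limit in the Euler scaling.

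We prove that at zero temperature this limit is governed by the equations of superfluid hydrodynamics,
\begin{equation}\label{euler}
\partial_t\varrho+\dv(\varrho u)=0,\qquad
\partial_tu+u\cdot\nabla u+\nabla(\mu+U)=0,\qquad \varrho=P'(\mu),
\end{equation}
where $P(\mu)$ is the pressure of the homogeneous BCS ground state with chemical potential $\mu$. Since $\varrho\nabla\mu=\nabla P(\mu)$, this is the barotropic compressible Euler system.

\medskip

The prediction that a paired Fermi gas flows like an ideal fluid, although it is collisionless, goes back to the sound mode of Bogoliubov and Anderson, see \cite{A,BN}. The system \eqref{euler} is the standard description of collective oscillations and expansion of superfluid atomic Fermi gases \cite{GPS}. Tonini, Werner and Castin \cite{TWC} obtained it from the BdG equation by a formal semiclassical expansion, and Urban and Schuck \cite{US} gave another formal derivation. To our knowledge no proof was available, for any interaction or density.

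The mathematical results on macroscopic limits of BCS theory concern other regimes. The static Ginzburg--Landau theory was derived near the critical temperature in \cite{FHSS}, whereas its usual time dependent version was shown in \cite{FHSchS} to be incompatible with the translation invariant BdG equation. The closest result to ours is due to Hainzl and Schlein \cite{HSch}. They obtain the time dependent Gross--Pitaevskii equation when $V$ has a two-body bound state and the density tends to zero, so that the pairs are well separated molecules. Chong, Lafleche and Saffirio \cite{CLS} treat the mean-field semiclassical scaling. There the pairing field drops out of the limiting one-particle dynamics, which is the Vlasov equation. In the present regime the pairs overlap, and both the Pauli principle and the pairing field act at leading order.

Derivations of Euler equations at fixed density by the relative entropy method \cite{Y} need a mechanism that maintains local equilibrium. This is a noise in \cite{OVY} and an ergodic hypothesis in \cite{NY}. We take the mechanism from adiabatic theory \cite{K}, in the nonlinear form of Fermanian Kammerer and Joye \cite{FJ}; see also \cite{GG,BS} for the Gross--Pitaevskii equation. The idea of \cite{FJ} is to linearise around an instantaneous nonlinear eigenvector, jointly in the deviation and its conjugate, after using gauge invariance to remove the phase. A term with no component along the kernel of the linearised operator can then be integrated by parts in time. The theorems of \cite{FJ} concern nonlinearities that are small and depend on finitely many coordinates, with a gap around this kernel. They do not apply to \eqref{bdg}, where the nonlinearity is large and sound waves close the gap. We show that the idea does apply to the stress tensor, locally in space.

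\subsection{Setup and main result}

For a function $f$ of the momentum we write $\int f=(2\pi)^{-d}\int f(p)\,dp$. We identify $f$ with the operator $f(p)$, whose kernel is denoted by $\check f(x-y)$. For $w$ in the Schwartz space $\cS$ and a bounded operator $A$, let $w\star A$ be the operator with kernel $w(x-y)A(x,y)$. Writing $w$ as a Fourier integral gives
\begin{equation}\label{schur}
\|w\star A\|\le(2\pi)^{-d}\|\hat w\|_{L^1}\|A\|.
\end{equation}
In this notation $\Delta=2V\star\alpha$, and $w\star f=(2\pi)^{-d}\hat w*f$ for functions of $p$. Throughout, $d\ge1$ and we assume:

\begin{enumerate}
\item[{\bf H$_0$}] $V\in\cS(\R^d)$ is real and even, and $U\in C^\infty(\R\times\T^d,\R)$.
\end{enumerate}

A {\it state} is an operator $0\le\Gamma\le1$ of the form \eqref{bdg} such that $\chi\gamma^{1/2}$ and $\chi p\gamma^{1/2}$ are Hilbert--Schmidt for all $\chi\in C_c^\infty(\R^d)$. Then $\alpha$ equals its transpose $\alpha^T$, and
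\begin{equation}\label{defD}
D:=\gamma-\gamma^2-\alpha\alpha^*\ge0 .
\end{equation}
With $\Phi(x,y)$ the kernel of $\gamma^{1/2}$, and derivatives acting on $x$, we define
\[
\rho(x)=\int|\Phi|^2dy,\qquad j(x)=\im\int\bar\Phi\,\nabla\Phi\,dy,\qquad
\kappa_{lm}(x)=\re\int\overline{\partial_l\Phi}\,\partial_m\Phi\,dy .
\]
For a real polynomial $b(p)=b_0+\sum b_lp_l+\sum b_{lm}p_lp_m$ and a real even $w\in\cS$, we set
\[
\rho_b=b_0\rho+\sum b_lj_l+\sum b_{lm}\kappa_{lm},\qquad \pi_w(y)=\int w(x-y)|\alpha(x,y)|^2dx .
\]
Note that $\int|\alpha(x,y)|^2dx\le\rho(y)$ by \eqref{defD}. The energy density and the stress tensor are
\[
\se=\tfrac12\tr\kappa+\pi_V,\qquad \sigma_{lm}=\kappa_{lm}-\pi_{z_l\partial_mV}.
\]
We write $\rho[\Gamma]$, and so on, when the state has to be specified. A state is {\it $\ell$-periodic} if it commutes with the translations by $\ell\Z^d$. The mean value of a periodic function $h$ is denoted by $\av h$. Inside such a mean, functions on $\T^d$ are evaluated at $X=\eps x$, and their derivatives are taken with respect to $X$. Finally $B:\sigma=\sum B_{lm}\sigma_{lm}$ and $(\nabla u)_{lm}=\partial_lu_m$.

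\begin{lem}\label{lem:cauchy}
For every $1/\eps$-periodic initial state, \eqref{bdg} has a unique global strongly continuous mild solution, and it consists of $1/\eps$-periodic states. For every smooth function $\varphi$ and smooth vector field $Y$ on $\T^d$,
\begin{equation}\label{cons}
\begin{gathered}
\frac d{dt}\av{\varphi\rho}=\av{\nabla\varphi\cdot j},\qquad
\frac d{dt}\av{\se}=-\av{\nabla U\cdot j},\\
\frac d{dt}\av{Y\cdot j}=\av{\nabla Y:\sigma-\rho\,Y\cdot\nabla U}+O\big(\eps\|Y\|_{C^3}\av\rho\big).
\end{gathered}
\end{equation}
\end{lem}

The problem is to close \eqref{cons}, that is, to express $\sigma$ through $\rho$ and $j$. To describe the equilibria, we associate with $\mu\in\R$ and a real function $\delta(p)$ the functions
\[
k=\frac{p^2}2-\mu,\qquad E=\sqrt{k^2+\delta^2},\qquad c=\frac kE,\qquad n=\frac{1-c}2,\qquad a=\frac\delta{2E}.
\]
They satisfy $c^2+4a^2=1$, or equivalently $a^2=n-n^2$. We use the following spectral hypotheses.

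\begin{enumerate}
\item[{\bf H$_1$}] There are an open interval $I$ and a smooth map $I\ni\mu\mapsto\delta_\mu\in\cS$, with $\delta_\mu$ real, even and not identically zero, such that $\inf E_\mu>0$ and the gap equation $\delta_\mu=-2V\star a_\mu$ holds.
\item[{\bf H$_2$}] For $\mu\in I$, the operator $L_-f=E_\mu f+V\star f$ on $L^2(\R^d)$ is nonnegative, with kernel $\C a_\mu$.
\end{enumerate}

Let $\Gamma_\mu$ be the state with $\gamma=n_\mu(p)$ and $\alpha=a_\mu(p)$. It is the negative spectral projector of the operator $H$ that it generates for $U=-\mu$, and it is our nonlinear eigenvector. Its pressure is $P(\mu)=\mu\rho[\Gamma_\mu]-\se[\Gamma_\mu]$. We show in Lemma~\ref{lem:lin} that $P'=\rho[\Gamma_\mu]>0$ and $P''>0$. Hence \eqref{euler} is a symmetrisable hyperbolic system with sound speed $(P'/P'')^{1/2}$, and smooth data have local smooth solutions.

\begin{prop}\label{prop:gap}
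Assume $\hat V\le0$ and $\hat V(0)<0$, and let $\mu_c=\inf{\rm spec}(p^2/2+V)$. Then {\bf H$_1$} and {\bf H$_2$} hold on $I=(\mu_c,\infty)$, and $P'$ maps $I$ onto $(0,\infty)$.
\end{prop}

This covers, for instance, $V(z)=-\lambda e^{-z^2}$ for every $\lambda>0$. We first state the result for this class. For $1/\eps$-periodic functions, $h^\eps\rightharpoonup h$ means that $\av{\varphi h^\eps}\to\int_{\T^d}\varphi h$ for all $\varphi\in C^\infty(\T^d)$.

\begin{thm}\label{thm:0}
Assume {\bf H$_0$}, $\hat V\le0$ and $\hat V(0)<0$. Let $(\varrho,u)$ be any smooth solution of \eqref{euler} on $[0,T]\times\T^d$ with $\varrho>0$. Let $\Gamma^\eps(t)$ be $1/\eps$-periodic solutions of \eqref{bdg} such that, as $\eps\to0$,
\begin{equation}\label{conv}
\rho^\eps\rightharpoonup\varrho,\qquad j^\eps\rightharpoonup\varrho u,\qquad
\se^\eps\rightharpoonup\tfrac12\varrho u^2+\mu\varrho-P(\mu)
\end{equation}
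at $t=0$. Then \eqref{conv} holds uniformly in $t\in[0,T]$, and so does $\sigma^\eps\rightharpoonup\varrho u\otimes u+P(\mu)\,{\rm Id}$. Initial states satisfying \eqref{conv} exist for every such $(\varrho,u)$.
\end{thm}

\begin{rem}
i) The third condition in \eqref{conv} expresses that the temperature is zero. Nothing is assumed on the phase of $\alpha$, and $u$ need not be small or irrotational.\\
ii) Our starting point is the usual BCS model, without direct and exchange terms, as in \cite{FHSS,FHSchS,HSch}. We do not derive it from the many-body Schr\"odinger equation, and we do not treat shocks or vacuum.
\end{rem}

The proof controls the modulated energy
\begin{equation}\label{defH}
\cH^\eps(t)=\av{\se^\eps-u\cdot j^\eps+\big(\tfrac12u^2-\mu\big)\rho^\eps+P(\mu)},
\end{equation}
in the tradition of \cite{Da,Y,Br}. Its time derivative is given by the deviation of the stress from the equilibrium pressure. This deviation is linear in the distance to equilibrium while $\cH^\eps$ is quadratic, so Gronwall's lemma does not apply. We invert the linearised BdG operator on the stress, and obtain a bounded gauge invariant observable whose fast time derivative cancels the linear term. The solvability condition is exactly the Euler pressure law. The remainder is bounded by the excess energy for {\it every} state, so that no bootstrap is needed. This decomposition of a current is analogous to the one in Varadhan's method for stochastic non-gradient systems \cite{V}. It gives the following quantitative statement, of which Theorem~\ref{thm:0} is a special case.

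\begin{thm}\label{thm:main}
Assume {\bf H$_0$}, {\bf H$_1$}, {\bf H$_2$}, let $(\mu,u):[0,T]\times\T^d\to I\times\R^d$ be a smooth solution of \eqref{euler}, and let $0<\eps\le1/16$.
\begin{enumerate}
\item Let $\Gamma^\eps(t)$ be a $1/\eps$-periodic solution of \eqref{bdg} with $\eta:=|\cH^\eps(0)|+\sqrt\eps\le1$. Then $|\cH^\eps(t)|\le C\eta$ on $[0,T]$. Moreover, for $\varphi\in C^\infty(\T^d)$, $b$ and $w$ as above, and $t\in[0,T]$,
\begin{equation}\label{rate}
\left|\av{\varphi\,(\rho^\eps_b+\pi^\eps_w)}-\int_{\T^d}\varphi\left(\int b(\cdot+u)\,n_\mu+\int_{\R^d}w|\check a_\mu|^2dz\right)dX\right|\le C_{\varphi,b,w}\sqrt\eta .
\end{equation}
\item There are initial states with $|\cH^\eps(0)|\le C\sqrt\eps$.
\end{enumerate}
The constants depend neither on $\eps$ nor on $\Gamma^\eps$.
\end{thm}

For example, if the gas starts in a homogeneous ground state and is driven by an arbitrary smooth $U$, then $\cH^\eps(0)=0$ and the error in \eqref{rate} is $O(\eps^{1/4})$. We do not claim that this rate is optimal.

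\subsection{Role of the pairing}

The coupling in Theorem~\ref{thm:0} may be arbitrarily weak, but for $d\ge2$ it cannot be zero. Take $V=U=0$ and the shear flow $u=(\sin2\pi X_2,0,\dots,0)$ with constant $\mu>0$, which is a stationary Euler flow. Let $\alpha=0$ and
\[
\gamma=\int\chi(x-z)\,\mathbf 1\big(|p-u(\eps z)|^2\le2\mu\big)\,\chi(x-z)\,dz,
\]
where $\chi$ is an $L^2$-normalised Gaussian of width $\eps^{-1/2}$. The Wigner function of $\gamma$ is a mollification of $\mathbf 1(|p-u(X)|^2\le2\mu)$ at scale $\sqrt\eps$ in $(X,p)$. So \eqref{conv} holds at $t=0$ with the pressure of the free gas. The Wigner function is then freely transported, which gives
\[
j_1^\eps(t)\rightharpoonup\sin(2\pi X_2)\int\mathbf 1(p^2\le2\mu)\cos(2\pi tp_2).
\]
This differs from $\varrho u_1$ for every $t\ne0$.

\subsection{Organisation of the paper}

Section~\ref{sec:states} studies the states $\Gamma_\mu$ and proves Proposition~\ref{prop:gap}. Section~\ref{sec:limit} reduces the theorems to two lemmas, one on the adiabatic corrector and one on localisation, and then proves them. Lemma~\ref{lem:cauchy} is proved in Appendix~\ref{app}.

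\section{Instantaneous BCS states}\label{sec:states}

Let $\tau$ be the trace per unit volume of periodic operators. We set $(A|B)=\tau(A^*B)$ and
\[
\|A\|_2^2=(A|A)=\av{\textstyle\int|A(x,\cdot)|^2dx}.
\]
This norm is invariant under transposition and adjunction, and $\|AB\|_2\le\|A\|_2\|B\|$. For functions of $p$ we have $(f|g)=\int\bar fg$. For a periodic function $h(x)$ we write $\|h\|_2^2=\av{|h|^2}$. The operator $fh$ has kernel $\check f(x-y)h(y)$, so that $\|fh\|_2=\|f\|_2\|h\|_2$ and $w\star(fh)=(w\star f)h$. We also have $\av{\rho_b}=\tau(b\gamma)$ and $\av{\pi_w}=(\alpha|w\star\alpha)$.

We put $\Lambda=(1+p^2)^{1/2}$ and drop the index $\mu$ when possible. Constants are uniform for $\mu$ in compact subsets of $I$, and never depend on the period.

\subsection{Excess energy and linearised operators}

Assume {\bf H$_1$} and {\bf H$_2$}, and let $\sR_\mu=\se-\mu\rho+P(\mu)$. We let $L_-$ act on operators by $L_-A=EA+V\star A$. This is its action on the relative variable $x-y$ of $A(x,y)$ at fixed $y$. The next identity is a zero temperature form of the energy estimates used in \cite{FHSS,DGHL}.

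\begin{lem}\label{lem:id}
For every periodic state,
\begin{equation}\label{id}
\av{\sR_\mu[\Gamma]}=\|E^{1/2}(\gamma-n)\|_2^2+\tau(ED)+(\alpha|L_-\alpha),
\end{equation}
and the three terms are nonnegative.
\end{lem}

\begin{proof}
The gap equation reads $L_-a=0$. Since $k=E(1-2n)$ and $a^2=n-n^2$, we get $P=-\int(kn-Ea^2)=\int En^2$. The first term in \eqref{id} equals $\tau(E\gamma^2)-2\tau(En\gamma)+P$. The other two add up to $\tau(E\gamma)-\tau(E\gamma^2)+(\alpha|V\star\alpha)$. The total is $\tau(k\gamma)+(\alpha|V\star\alpha)+P$. Positivity follows from \eqref{defD} and {\bf H$_2$}.
\end{proof}

We introduce a second operator on $L^2(\R^d)$,
\begin{equation}\label{Lplus}
L_+f=Ef+c\,V\star(cf)=4Ea^2f+cL_-(cf).
\end{equation}
Its meaning is the following. Translation invariant pure states near $\Gamma_\mu$ have, to first order, $\gamma=n+2af_1$ and $\alpha=a+cf_1+if_2$ with $f_1,f_2$ real. For $U=-\mu$, the linearisation of \eqref{bdg} is $\eps\dot f_1=2L_-f_2$, $\eps\dot f_2=-2L_+f_1$. This system is the counterpart of the non self-adjoint operator of \cite{FJ}. We will need a nonlinear version of the second equation, namely \eqref{key} below.

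\begin{lem}\label{lem:lin}
a) There is $c_0>0$ such that $(f|L_-f)\ge c_0\|\Lambda f\|_2^2$ for $f\perp a$. The operator $L_+$ is positive and boundedly invertible.\\
b) $L_+^{-1}$ is continuous on $\cS$, depends smoothly on $\mu$, and preserves real even functions.\\
c) With $h_\mu=L_+^{-1}a$, we have $\partial_\mu n=2ah_\mu$ and $\partial_\mu a=ch_\mu$.\\
d) $P'=\int n$, $P''=2(a|L_+^{-1}a)>0$, and $\sigma[\Gamma_\mu]=P(\mu)\,{\rm Id}$.
\end{lem}

\begin{proof}
a) Both $L_\pm$ are relatively compact perturbations of $E$, so their essential spectra lie in $[\inf E,\infty)$. Thus $L_-$ has a gap above $0$. Combining this with $L_-\ge\Lambda^2/4-C$ gives the first claim. By \eqref{Lplus}, $L_+\ge0$, and $L_+f=0$ forces $af=0$ and $cf=\lambda a$ for some $\lambda\in\C$. Multiplying the last relation by $a$ gives $\lambda=0$. Hence $f=(c^2+4a^2)f=0$. This argument concerns a single $\mu$. Local uniformity follows from the norm continuity of $\mu\mapsto L_\pm-p^2/2$.

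b) If $L_+g=f$, then $g=E^{-1}(f-cV\star(cg))$. The operator $V\star$ is smoothing and preserves polynomial decay, and $E^{-1}$ gains two powers of $\Lambda$. Iterating gives continuity on $\cS$, locally uniformly in $\mu$. Smoothness then follows from the resolvent identity. Finally $L_+$ commutes with conjugation and with parity.

c) Differentiating $a^2=n-n^2$ gives $2a\,\partial_\mu a=c\,\partial_\mu n$. Therefore $h=c\,\partial_\mu a+2a\,\partial_\mu n$ satisfies $\partial_\mu n=2ah$ and $\partial_\mu a=ch$. The gap equation implies $ka+cV\star a=0$. Differentiating this and using $V\star a=-Ea$, we get
\[
-a+Ec^2h+4Ea^2h+cV\star(ch)=0,
\]
that is, $L_+h=a$.

d) By Lemma~\ref{lem:id}, $\mu'\mapsto\sR_{\mu'}[\Gamma_\mu]$ is minimal at $\mu'=\mu$. This gives $P'=\int n$, and c) gives $P''$. For a real matrix $B$, the value of $\se-\mu\rho$ in the state $(n(e^{sB}p),a(e^{sB}p))$ is
\[
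e^{-s\tr B}\left(\int k(e^{-sB}p)\,n+\int_{\R^d}V(e^{sB^T}z)|\check a(z)|^2dz\right).
\]
It is minimal at $s=0$, where its derivative is $P\tr B-B:\sigma[\Gamma_\mu]$.
\end{proof}

\subsection{Attractive potentials}

We prove Proposition~\ref{prop:gap}. Existence and uniqueness for the gap equation are known in dimension three \cite{HHSS,HS}. We include the argument because we need all dimensions, and smoothness in $\mu$.

\begin{proof}
{\it Existence.} Fix $\mu>\mu_c$. We minimise $\cF(n,a)=\int kn+(a|V\star a)$ over the convex set of real pairs with $a^2\le n-n^2$ and $\int\Lambda^2n<\infty$. We have
\[
\cF\ge\int(k-\|V\|_\infty)n\ge\tfrac14\int\Lambda^2n-C.
\]
Along a weakly convergent minimising sequence, $\check a$ is bounded in $H^1$, so the interaction term converges. The term $\int kn$ is lower semicontinuous. Hence a minimiser exists, and since $\hat V\le0$ we may take $a\ge0$.

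We claim that $a\ne0$. For $f$ real, bounded and compactly supported, take $a=sf$ and $n=\frac12(1-{\rm sgn}(k)\sqrt{1-4s^2f^2})$. Then
\[
\cF(n,a)=\inf\cF(\cdot,0)+s^2\left(\int|k|f^2+(f|V\star f)\right)+O(s^4).
\]
If $\mu_c<\mu\le0$, the bracket can be made negative by the definition of $\mu_c$. If $\mu>0$, take $f=\mathbf 1(|k|\le1)/(|k|+\lambda)$. Then $\int|k|f^2\le\int f$, and $\int f\to\infty$ as $\lambda\downarrow0$. Covering the support of $f$ by a fixed number of small cubes and using $\hat V(0)<0$, we get $(f|V\star f)\le-C^{-1}(\int f)^2$. This proves the claim.

Set $\delta=-2V\star a\ge0$. The minimiser also minimises the linearised functional $\int(kn-\delta a)$ over the convex set. Pointwise minimisation gives $n=\frac12(1-k/E)$ and $a=\delta/2E$. Since $\hat V<0$ near $0$, the nonempty open set $\{\delta>0\}$ contains a neighbourhood of fixed radius of each of its points. Hence $\delta>0$ everywhere and $\inf E>0$. Iterating $\delta=-V\star(\delta/E)$ shows that $\delta\in\cS$.

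{\it Hypothesis} {\bf H$_2$}. It follows from the ground state representation
\[
(f|L_-f)=\frac1{2(2\pi)^{2d}}\iint|\hat V(p-p')|\,a(p)a(p')\left|\frac{f(p)}{a(p)}-\frac{f(p')}{a(p')}\right|^2dp\,dp' .
\]
The computation of Lemma~\ref{lem:id} applies to $\cF$. It shows that whenever a nonzero real $\delta\in\cS$ solves the gap equation, with $\inf E>0$ and {\bf H$_2$}, the minimisers of $\cF$ are exactly $(n,\pm a)$. So the positive solution $\delta_\mu$ is unique, and therefore even.

{\it Smoothness.} For $m>d$, consider the equation $\delta+V\star(\delta/E)=0$ in the space of real continuous functions with norm $\|\Lambda^m\delta\|_\infty$. Its derivative at $\delta_\mu$ is $f\mapsto f+V\star(c^2f/E)$, a compact perturbation of the identity. If $f$ is in its kernel, then $L_+(cf/E)=0$. Lemma~\ref{lem:lin} a) gives $cf=0$, and then $f=0$. The implicit function theorem yields a smooth branch of solutions for $\mu'$ near $\mu$, and they lie in $\cS$ as before.

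Along this branch $L_-$ changes by a small bounded operator. Its spectrum below half of the original gap is thus one simple eigenvalue, which is $0$ by the gap equation. Hence {\bf H$_2$} holds on the branch. By uniqueness, and positivity at $p=0$, the branch is $\delta_{\mu'}$. As $m$ is arbitrary and $p$-derivatives can be put on $\hat V$, we obtain {\bf H$_1$}.

{\it Range of densities.} We have $P(\mu)\ge\int\max(-k,0)$, which is superlinear in $\mu$, so $P'\to\infty$ as $\mu\to\infty$. Next, $\min\cF\le0$, $n=n^2+a^2$ and $\mu_c\le0$ imply
\[
\tfrac12\int p^2n^2\le(\mu-\mu_c)\int n.
\]
As $\mu\downarrow\mu_c$, $\int\Lambda^2n$ stays bounded and $0\le n\le1$. It follows that $P'=\int n\to0$.
\end{proof}

\section{The hydrodynamic limit}\label{sec:limit}

\subsection{Proof of Theorems \ref{thm:0} and \ref{thm:main}}

We begin with the class of observables that we use. For $F\in\cS(\R^{2d})$ and a bounded operator $A$, let
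\[
\Psi_F[A](z)=\iint F(x-z,y-z)A(x,y)\,dx\,dy .
\]
This is understood as a trace. As $F$ is the kernel of a trace class operator, $|\Psi_F[A]|\le C_F\|A\|$. A {\it local density} is a map from states to functions of the form
\begin{equation}\label{local}
\sO[\Gamma]={\rm const}+\rho_b+\pi_w+\re\sum_{l=1}^M\overline{\Psi_{F_l}[A_l]}\,\Psi_{F_l'}[A'_l],\qquad A_l,A_l'\in\{\alpha,\gamma\Delta\}.
\end{equation}
In a {\it family} $\sO_\theta$ of local densities, the real constant and $b,w,F_l,F_l'$ depend smoothly on a parameter $\theta$ in a compact box $\Theta$.

For $v\in\R^d$, let $\Gamma^v$ be the state seen from the frame moving with velocity $v$:
\[
\gamma^v=e^{-iv\cdot x}\gamma e^{iv\cdot x},\qquad\alpha^v=e^{-iv\cdot x}\alpha e^{-iv\cdot x}.
\]
Replacing $\Gamma$ by $\Gamma^v$ in \eqref{local} amounts to replacing $b$ by $b(\cdot-v)$ and each $F$ by $e^{-iv\cdot(x+y)}F$, because the phases $e^{-2iv\cdot z}$ cancel in the products. Thus $\Gamma\mapsto\sO_\theta[\Gamma^v]$ is again a family. With $\sN=1+\rho+\tr\kappa$, we get for bounded $v$ the pointwise estimate
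\begin{equation}\label{lip}
|\sO_\theta[\Gamma^v]|+|\nabla_{\theta,v}\sO_\theta[\Gamma^v]|\le C\,\sN[\Gamma].
\end{equation}
Given smooth fields $\theta:\T^d\to\Theta$ and $u:\T^d\to\R^d$ and a $1/\eps$-periodic state, we define the modulated mean
\[
\{\sO\}=\av{y\mapsto\sO_{\theta(\eps y)}\big[\Gamma^{u(\eps y)}\big](y)}.
\]
In particular $\cH^\eps=\{\sR\}$. For $\theta=(\mu,B)$ in a box $\Theta\subset I\times\R^{d\times d}$, we introduce the stress defect
\begin{equation}\label{defS}
\sS_\theta=B:\sigma-\tr B\left(P(\mu)+\frac{P'(\mu)}{P''(\mu)}\big(\rho-P'(\mu)\big)\right).
\end{equation}

\begin{lem}[Adiabatic corrector]\label{lem:corr}
There are families of local densities $\sG_\theta$, $\sJ_\theta$ and a constant $C_0$ with the following properties.\\
a) For all $\theta\in\Theta$ and all periodic states, of any period, $|\av{\sS_\theta+\sJ_\theta}|\le C_0\av{\sR_\mu}$.\\
b) Let $\theta(t,X)$ and $u(t,X)$ be smooth on $[0,T]\times\T^d$. Then, uniformly over all $1/\eps$-periodic solutions of \eqref{bdg},
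\[
\{\sG\}=O(1),\qquad\eps\frac d{dt}\{\sG\}=\{\sJ\}+O(\eps).
\]
Moreover, for $\sO=\rho_b+\pi_w$ with $b,w$ in bounded sets, and all periodic states,
\begin{equation}\label{sqrt}
\big|\av{\sO[\Gamma]}-\sO[\Gamma_\mu]\big|\le C\big(\av{\sR_\mu}^{1/2}+\av{\sR_\mu}\big).
\end{equation}
\end{lem}

\begin{lem}[Localisation]\label{lem:loc}
Let $\eps\le1/16$.\\
a) Let $\sO_\theta$ be a family such that $\av{\sO_\theta}\ge0$ for all $\theta\in\Theta$ and all periodic states, of any period. Then $\{\sO\}\ge-C\sqrt\eps\av\sN$ for all $1/\eps$-periodic states. The constant depends only on the family and on the $C^1$ norms of the fields $\theta$ and $u$.\\
b) For all smooth $(\mu,u):\T^d\to I\times\R^d$, there is a $1/\eps$-periodic state with $|\{\sR\}|\le C\sqrt\eps$.
\end{lem}

We take these lemmas for granted and prove the theorems. Theorem~\ref{thm:main}(2) is Lemma~\ref{lem:loc} b). For part (1), write $\cH=\cH^\eps$. Since $|j|^2\le\rho\tr\kappa$ and $|\pi_V|\le C\rho$, we have $\cH\ge\tau((p^2/4-C)\gamma)-C$. Using $0\le\gamma\le1$, this gives
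\begin{equation}\label{NH}
\av\sN\le8\cH+C.
\end{equation}
By \eqref{cons}, up to an error $O(\eps\av\sN)$,
\[
\dot\cH=\av{-(j-\rho u)\cdot(\partial_tu+\nabla U)-\nabla u:\sigma+j\cdot\nabla\big(\tfrac12u^2-\mu\big)-\rho\,\partial_t\mu+\partial_tP(\mu)}.
\]
We insert the second equation of \eqref{euler} and set $D_t=\partial_t+u\cdot\nabla$. Since $\av{\partial_tP}=\av{P'D_t\mu+P\dv u}$, the right side becomes
\[
\av{-\nabla u:(\sigma-u\otimes j-j\otimes u+\rho\,u\otimes u)-(\rho-P')D_t\mu+P\dv u}.
\]
The tensor in parentheses is $\sigma[\Gamma^v]$ at $v=u$. The continuity equation gives $D_t\mu=-(P'/P'')\dv u$. Therefore, with the field $\theta=(\mu,\nabla u)$,
\[
\dot\cH=-\{\sS\}+O(\eps\av\sN).
\]
By Lemma~\ref{lem:corr} a), the family $C_0\sR+\sS+\sJ$ satisfies the assumption of Lemma~\ref{lem:loc} a). Together with Lemma~\ref{lem:corr} b), this yields
\[
\frac d{dt}\big(\cH-\eps\{\sG\}\big)=-\{\sS+\sJ\}+O(\eps\av\sN)\le C_0\cH+C\sqrt\eps\av\sN .
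\]
We integrate, use \eqref{NH}, and apply Gronwall's lemma to $\max(\cH,0)$. We obtain $\cH\le C\eta$ and $\av\sN\le C$ on $[0,T]$. Lemma~\ref{lem:loc} a) applied to $\sR$ gives $\cH\ge-C\sqrt\eps$.

To prove \eqref{rate} we may assume that $\varphi$ is real and $|\varphi|\le1$. Let $\sO^v=\rho_{b(\cdot+v)}+\pi_w$, so that $\sO^v[\Gamma^v]=(\rho_b+\pi_w)[\Gamma]$. Consider the family
\[
C_1(\sR_\mu+\lambda^2)+\lambda\beta\big(\sO^v-\sO^v[\Gamma_\mu]\big),\qquad\lambda\in[0,1],\quad\beta\in[-1,1],
\]
with parameters $(\mu,v,\lambda,\beta)$. By \eqref{sqrt}, its mean is nonnegative if $C_1$ is large. We apply Lemma~\ref{lem:loc} a) with the fields $v=u$, $\beta=\pm\varphi$ and the constant $\lambda=\sqrt\eta$. The left side of \eqref{rate} is then at most $C(\cH+\eta+\sqrt\eps)/\sqrt\eta\le C'\sqrt\eta$. This proves Theorem~\ref{thm:main}.

Finally, \eqref{conv} at $t=0$ and \eqref{defH} imply $\cH^\eps(0)\to0$. So Theorem~\ref{thm:0} follows from Theorem~\ref{thm:main}, Proposition~\ref{prop:gap} and Lemma~\ref{lem:lin} d). \qed

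\subsection{Structure of states with given excess energy}\label{sec:structure}

Fix $\mu$ and a periodic state, and set
\[
r=\av{\sR_\mu[\Gamma]}^{1/2},\qquad q=\gamma-n .
\]
We do not assume that $r$ is small. Even when it is, $\alpha$ need not be close to a constant multiple of $a$, because its phase can vary slowly at little cost. As in \cite{FHSS}, we factor out an order parameter. We smooth it, so that the Pauli principle makes it bounded.

Let $\zeta$ be a fixed centred Gaussian with integral one. For a real even $f\in\cS$, put
\[
m_f[A]=\Psi_F[A]\quad\text{with}\quad F(x,y)=\tfrac12\check f(x-y)\big(\zeta(x)+\zeta(y)\big).
\]
Then $m_f[A^T]=m_f[A]$. Since $\alpha$ is symmetric, $m_f[\alpha]$ is the convolution of $\zeta$ with $y\mapsto\int\check f(x-y)\alpha(x,y)dx$. For periodic $A$ and $h$, and $\tilde h=\zeta*h$, we have
\begin{equation}\label{dual}
\av{\bar h\,m_f[A]}=\tfrac12\big(f\tilde h+\tilde hf\,\big|\,A\big).
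\end{equation}
The commutator $[h,f]$ has kernel $\check f(x-y)(h(x)-h(y))$. This gives the first of the bounds
\begin{equation}\label{comm}
\|\Lambda[h,f]\|_2\le C_f\|\nabla h\|_2,\qquad\|m_f[A]\|_2\le C_f\|\Lambda^{-1}A\|_2 .
\end{equation}
The second follows from the first and \eqref{dual}, because $\|\tilde h\|_2+\|\nabla\tilde h\|_2\le C\|h\|_2$. We define
\[
a_*=a/\|a\|_2^2,\qquad\psi=m_{a_*}[\alpha],\qquad\xi=\alpha-a\psi .
\]

\begin{lem}\label{lem:struct}
We have $\|\psi\|_\infty\le C$, $\tau(\Lambda^2D)\le Cr^2$ and
\[
\|\Lambda q\|_2+\|\Lambda\xi\|_2+\|\nabla\psi\|_2+\big\||\psi|^2-1\big\|_2\le Cr .
\]
\end{lem}

\begin{proof}
The bound on $\psi$ follows from $\|\alpha\|\le1$, and those on $q$ and $D$ from \eqref{id}. Let $\phi(y)=\int\check a_*(x-y)\alpha(x,y)dx$, so that $\psi=\zeta*\phi$. For each $y$, $\xi_0=\alpha-a\phi$ is orthogonal to $\check a$ in the relative variable. Hence $\|\Lambda\xi_0\|_2\le Cr$ by \eqref{id} and Lemma~\ref{lem:lin} a). The symmetry of $\alpha$ gives $[\phi,a]=\xi_0-\xi_0^T$. In terms of the Fourier coefficients $\phi_\omega$ of $\phi$, this implies
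\[
\sum_\omega|\phi_\omega|^2\int_{\R^d}|\check a(z)|^2|e^{i\omega\cdot z}-1|^2dz\le Cr^2 .
\]
As a function of $\omega\in\R^d$, the integral is continuous and positive away from $0$. It has a positive limit at infinity and a positive definite Hessian at $0$. So it is at least $C^{-1}\min(1,|\omega|^2)$. It follows that $\|\psi-\phi\|_2+\|\nabla\psi\|_2\le Cr$, and then $\|\Lambda\xi\|_2\le Cr$.

Let $h=|\psi|^2-1$, so that $\|\nabla h\|_2\le Cr$. We compare the two expressions
\begin{equation}\label{pure}
\alpha\alpha^*=a|\psi|^2a+\xi\bar\psi a+\alpha\xi^*,\qquad
\alpha\alpha^*=a^2+q-nq-qn-q^2-D .
\end{equation}
Since $\|q\|\le1$ and $\|D\|_2^2\le\tau(D)$, they give $\|aha\|_2\le Cr$. By \eqref{comm}, $\|a^2\|_2\|h\|_2=\|a^2h\|_2\le Cr$.
\end{proof}

We next show that, to first order, all the quantities of interest are values of a single linear form. We write $\simeq$ for equality up to an error bounded by $Cr^2$. For real $f\in\cS$, define
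\begin{gather*}
\cQ(f)=\tau(f\gamma)-\int fn,\qquad
\cY(f)=\re(f\psi|\xi)+\tfrac12(f|a)\av{|\psi|^2-1},\\
\cX(f)=\cY(cf)+\cQ(2af).
\end{gather*}
By Lemma~\ref{lem:struct}, $|\cX(f)|\le C_fr$. The form $\cQ$ is also defined when $f$ is the sum of a real Schwartz function and a real polynomial of degree at most two. We call such $f$ admissible.

\begin{lem}\label{lem:X}
For admissible $b$, real $f\in\cS$ and real even $w\in\cS$,
\[
\cQ(b)\simeq\cX(2ab),\qquad\cY(f)\simeq\cX(cf),\qquad(\alpha|w\star\alpha)-(a|w\star a)\simeq2\cX\big(c\,(w\star a)\big).
\]
\end{lem}

\begin{proof}
Let $M$ be either $w\star$ or left multiplication by an admissible function. We expand $\alpha=a\psi+\xi$ and use $M(a\psi)=(Ma)\psi$ and $|(\xi|M\xi)|\le C\|\Lambda\xi\|_2^2$. This gives
\begin{equation}\label{M}
(\alpha|M\alpha)\simeq(a|Ma)+2\cY(Ma).
\end{equation}
For admissible $f_0$, the second formula in \eqref{pure} and Lemma~\ref{lem:struct} give $(\alpha|f_0\alpha)\simeq(a|f_0a)+\cQ(cf_0)$. Hence
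\[
\cQ(cf_0)\simeq2\cY(af_0).
\]
Since $c=1-2n$, the function $cb$ is admissible. Taking $f_0=cb$ and then $f_0=2af$, we find
\begin{align*}
\cX(2ab)&=2\cY(acb)+\cQ(4a^2b)\simeq\cQ\big((c^2+4a^2)b\big)=\cQ(b),\\
\cX(cf)&=\cY(c^2f)+\cQ(2acf)\simeq\cY\big((c^2+4a^2)f\big)=\cY(f).
\end{align*}
The last claim follows from the second and \eqref{M}.
\end{proof}

For $\sO=\rho_b+\pi_w$ we have thus shown that
\begin{equation}\label{Olin}
\av{\sO[\Gamma]}-\sO[\Gamma_\mu]\simeq2\cX(f_\sO),\qquad f_\sO=ab+c\,(w\star a).
\end{equation}
This proves \eqref{sqrt}. By Lemma~\ref{lem:lin} c), the same function governs the variation of $\sO$ along the equilibria:
\begin{equation}\label{Oeq}
\partial_{\mu'}\sO[\Gamma_{\mu'}]\big|_{\mu'=\mu}=2(f_\sO|L_+^{-1}a).
\end{equation}

\subsection{The adiabatic corrector}

We prove the remaining parts of Lemma~\ref{lem:corr}.

\begin{proof}
For $\theta=(\mu,B)$, let $\sO=\rho_b+\pi_w$ with the even functions
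\[
b(p)=p\cdot Bp-\frac{P'(\mu)}{P''(\mu)}\tr B,\qquad w(z)=-\sum B_{lm}z_l\partial_mV(z).
\]
By Lemma~\ref{lem:lin} d),
\[
\sO[\Gamma_{\mu'}]=\tr B\left(P(\mu')-\frac{P'(\mu)}{P''(\mu)}P'(\mu')\right).
\]
Hence $\sS_\theta=\sO-\sO[\Gamma_\mu]$, and the left side of \eqref{Oeq} vanishes. Set $g=L_+^{-1}f_\sO$. This is a real even Schwartz function depending smoothly on $\theta$, and \eqref{Oeq} says that
\begin{equation}\label{orth}
(g|a)=0 .
\end{equation}
With $Z=Z_\mu[\Gamma]=k\alpha+V\star\alpha-\gamma\Delta$, we define
\begin{equation}\label{defG}
\sG_\theta=\im\big(\overline{m_{a_*}[\alpha]}\,m_g[\alpha]\big),\qquad
\sJ_\theta=2\re\big(\overline{m_{a_*}[Z]}\,m_g[\alpha]-\overline{m_{a_*}[\alpha]}\,m_g[Z]\big).
\end{equation}
These are families of local densities, since $k$ and $V\star$ can be moved onto the test kernels.

\medskip
a) From $\gamma=n+q$, $\Delta=2V\star\alpha$ and $L_-(a\psi)=0$, we get
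\[
Z=cL_-\xi-q\Delta .
\]
Therefore $\|\Lambda^{-1}Z\|_2\le Cr$ by Lemma~\ref{lem:struct} and \eqref{schur}, and $\|m_{a_*}[Z]\|_2\le Cr$ by \eqref{comm}. Because of \eqref{orth}, $m_g[\alpha]$ is the convolution of $\zeta$ with $\int\check g(x-y)\xi(x,y)dx$, so that $\|m_g[\alpha]\|_2\le Cr$. The first term of $\sJ_\theta$ thus has mean $O(r^2)$.

For the second term we use \eqref{dual} with $h=\psi$. By \eqref{comm} and $\|\tilde\psi-\psi\|_2\le C\|\nabla\psi\|_2$, we have $\|\Lambda(g\tilde\psi+\tilde\psi g-2g\psi)\|_2\le Cr$. Hence
\[
\av{\sJ_\theta}\simeq-2\re(g\psi|Z)=-2\re\big((L_-(cg))\psi\,\big|\,\xi\big)+2\re\tau(q\,\Delta\bar\psi g).
\]
Since $L_-(cg)\perp a$, the first term equals $-2\cY(L_-(cg))$. Next, $\Delta=-2Ea\psi+2V\star\xi$, so that
\[
\Delta\bar\psi g+2Eag=-2Ea(|\psi|^2-1)g+2(V\star\xi)\bar\psi g .
\]
By Lemma~\ref{lem:struct}, the right side is $O(r)$ in the norm $\|\cdot\|_2$. Thus $\tau(q\Delta\bar\psi g)\simeq-2\cQ(Eag)$. Lemma~\ref{lem:X} and \eqref{Lplus} now give
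\begin{equation}\label{key}
\av{\sJ_\theta}\simeq-2\cX\big(cL_-(cg)+4Ea^2g\big)=-2\cX(L_+g)=-2\cX(f_\sO).
\end{equation}
Adding \eqref{Olin}, we obtain $\av{\sS_\theta+\sJ_\theta}\simeq0$.

\medskip
b) The upper right entry of \eqref{bdg} reads
\begin{equation}\label{eqalpha}
i\eps\partial_t\alpha=Z_0+Z_0^T,\qquad Z_0=\big(\tfrac12p^2+U(t,\eps x)\big)\alpha+V\star\alpha-\gamma\Delta .
\end{equation}
For constant $\mu$ and $v$ it follows that, in the sense of distributional kernels,
\[
i\eps\partial_t\alpha^v+iv\cdot(\nabla_x+\nabla_y)\alpha^v=Z_\mu[\Gamma^v]+Z_\mu[\Gamma^v]^T+\big(v^2+2\mu+U(t,\eps x)+U(t,\eps y)\big)\alpha^v .
\]
We apply $m_f$ at the point $z$. Replacing $U(t,\eps x)$ and $U(t,\eps y)$ by $U(t,\eps z)$ changes the test kernel by $O(\eps)$ in trace norm. So, uniformly in $z$,
\[
i(\eps\partial_t+v\cdot\nabla_z)m_f[\alpha^v]=2m_f\big[Z_\mu[\Gamma^v]\big]+\big(v^2+2\mu+2U(t,\eps z)\big)m_f[\alpha^v]+O(\eps).
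\]
The coefficient of $m_f[\alpha^v]$ is real and independent of $f$, so it cancels in $\sG_\theta$. This is where gauge invariance is used. We get
\[
(\eps\partial_t+v\cdot\nabla_z)\,\sG_\theta[\Gamma^v]=\sJ_\theta[\Gamma^v]+O(\eps).
\]
The density $\sG_\theta[\Gamma^v]$ and its derivatives in $(\theta,v)$ are bounded uniformly in the state, since $\sG_\theta$ contains only product terms in \eqref{local}. Let $G(t,z)$ be its value at $\theta=\theta(t,\eps z)$ and $v=u(t,\eps z)$. The chain rule gives
\[
\eps\partial_tG+\dv_z\big(u(t,\eps z)G\big)=\sJ_{\theta(t,\eps z)}\big[\Gamma^{u(t,\eps z)}\big](z)+O(\eps).
\]
Taking the mean in $z$ proves b).
\end{proof}

\subsection{Localisation}

We prove Lemma~\ref{lem:loc} by averaging over the position of a box, as in the sliding method of \cite{CLY}.

\begin{proof}
Say that two states agree on an open set $\Omega$ if they have the same $\mathbf 1_\Omega\gamma\mathbf 1_\Omega$ and the same $\mathbf 1_\Omega\alpha\mathbf 1_\Omega$. We claim that in this case, for almost every $y$ and with $R=\dist(y,\Omega^c)$,
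\begin{equation}\label{quasi}
\big|\sO_\theta[\Gamma]-\sO_\theta[\Gamma']\big|(y)\le C(1+R)^{-2}\big(\sN[\Gamma]+\sN[\Gamma']\big)(y).
\end{equation}
For $R\le1$ this follows from \eqref{lip}, so let $R>1$. The densities $\rho_b$ coincide at $y$. The densities $\pi_w$ differ by at most $2\rho(y)\sup_{|z|\ge R}|w(z)|$. In $\Psi_F[A](y)$, we restrict both variables of the test kernel to the ball of radius $R/2$ around $y$. This costs $O(R^{-2})$ in trace norm. In $\Delta$, we cut $V$ off smoothly to $|z|<R/2$, which costs $O(R^{-2})$ by \eqref{schur}. The resulting expression depends only on $\mathbf 1_\Omega\gamma\mathbf 1_\Omega$ and $\mathbf 1_\Omega\alpha\mathbf 1_\Omega$. Since all factors $\Psi_F[A]$ are bounded, \eqref{quasi} follows.

Let $Q_z$ be the open cube with centre $z$ and side $\ell\ge4$. Choose $\chi\in C_c^\infty(Q_z)$ with $0\le\chi\le1$, $|\nabla\chi|\le C$, and $\chi=1$ on the concentric cube of side $\ell-2$. For any state, the pair $(\chi\gamma\chi,\chi\alpha\chi)$ defines a state on $L^2(Q_z)$, because $0\le\chi\Gamma\chi+{\rm diag}(0,1-\chi^2)\le1$. We call it the cut-off of $\Gamma$ to $Q_z$. It agrees with $\Gamma$ on the smaller cube, and its density $\sN$ is at most $C\sN[\Gamma]$.

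\medskip
a) Take $\ell=\eps^{-1/2}$. Fix $z$, and put $\theta_z=\theta(\eps z)$ and $v_z=u(\eps z)$. Let $\Gamma'$ be the direct sum of the translates by $\ell\Z^d$ of the cut-off of $\Gamma^{v_z}$ to $Q_z$. This is an $\ell$-periodic state, so $\int_{Q_z}\sO_{\theta_z}[\Gamma']\ge0$ by assumption. We replace $\Gamma'$ by $\Gamma^{v_z}$ using \eqref{quasi}, and then unfreeze the parameters using \eqref{lip}. This gives
\[
\int_{Q_z}\sO_{\theta(\eps y)}\big[\Gamma^{u(\eps y)}\big](y)\,dy\ge-C\int_{Q_z}\Big(\eps\ell+\big(1+\dist(y,\partial Q_z)\big)^{-2}\Big)\sN[\Gamma](y)\,dy .
\]
We divide by $\ell^d$ and average over $z$ in a period cell of $\Gamma$. The result is
\[
\{\sO\}\ge-C(\eps\ell+\ell^{-1})\av\sN=-2C\sqrt\eps\av\sN .
\]

b) Tile a period cell by cubes $Q_z$ of a common side $\ell\in[\eps^{-1/2},2\eps^{-1/2}]$. In each of them take the cut-off of $(\Gamma_{\mu(\eps z)})^{-u(\eps z)}$. Let $\Gamma$ be the direct sum, extended periodically. Then $\sN[\Gamma]\le C$, and $\Gamma^{u(\eps z)}$ agrees with $\Gamma_{\mu(\eps z)}$ on the smaller cube inside $Q_z$. Since $\sR_\mu[\Gamma_\mu]$ vanishes identically, \eqref{quasi} and \eqref{lip} give $|\{\sR\}|\le C(\eps\ell+\ell^{-1})\le C'\sqrt\eps$.
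\end{proof}

\appendix
\section{The Cauchy problem and the conservation laws}\label{app}

We prove Lemma~\ref{lem:cauchy}. For states with finitely many particles, well-posedness in the energy space is established in \cite{BSS}.

{\it Existence.} By \eqref{schur}, $H-{\rm diag}(p^2/2,-p^2/2)$ is bounded and Lipschitz in $\Gamma$ for the operator norm. Duhamel's formula therefore has a unique local solution among strongly continuous families of bounded self-adjoint periodic operators of the form \eqref{bdg}. This solution equals $\mathcal U(t)\Gamma(0)\mathcal U(t)^*$, where $\mathcal U$ is the unitary propagator of $H(t)/\eps$. Hence $0\le\Gamma(t)\le1$, and the solution is global.

{\it Regularity.} Let $\Phi_1,\Phi_2$ be the rows of $\mathcal U(t)\Gamma(0)^{1/2}$. Then $\gamma=\Phi_1\Phi_1^*$, $\alpha=\Phi_1\Phi_2^*$ and $\|\Phi_2\|\le1$. Regarding $\Phi_2$ as given, $\Phi_1$ solves the linear equation
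\[
i\eps\partial_t\Phi_1=\big(\tfrac12p^2+U+\mathcal V(t)\big)\Phi_1,\qquad\mathcal V(t)\Phi=2\big(V\star(\Phi\Phi_2^*)\big)\Phi_2 .
\]
For integers $m\ge0$, let $\mathfrak S^m$ be the Hilbert space of rows of periodic kernels with norm $\|\Lambda^m\Phi\|_2$. The operator $U+\mathcal V(t)$ is symmetric on $\mathfrak S^0$. It is bounded and strongly continuous in $t$ on each $\mathfrak S^m$, and it is bounded for the operator norm. The Dyson series converges in all these norms. So the propagator preserves each $\mathfrak S^m$, and $\Phi_1\in C(\R,\mathfrak S^1)$. Thus $\Gamma(t)$ is a state.

{\it Conservation laws.} Let $A$ be one of $\varphi(\eps x)$, $\frac12(Y(\eps x)\cdot p+p\cdot Y(\eps x))$ and $p^2/2$. Left multiplication by $A$ commutes with right multiplication by $\Phi_2^*$. Therefore
\begin{equation}\label{ehr}
\eps\frac d{dt}\tau(A\gamma)=\tau\big(i[\tfrac12p^2+U,A]\gamma\big)+2\big(\alpha\,\big|\,i[V\star,A]\alpha\big).
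\end{equation}
To justify this, solve the linear equation with data in $\mathfrak S^4$, keeping $\Phi_2$ fixed, and pass to the limit in the time-integrated identity. All its terms are continuous on $\mathfrak S^1$.

For $A=\varphi$, the last term of \eqref{ehr} vanishes and we get the continuity equation. For the second choice of $A$, the first term is
\[
\eps\av{\nabla Y:\kappa-\rho\,Y\cdot\nabla U}-\tfrac14\eps^3\av{\rho\,\textstyle\sum_l\partial_l^2\dv Y}.
\]
Since $|\alpha(x,y)|^2$ is symmetric and $\nabla V$ is odd, the second term is the mean in $y$ of
\[
-\int\big(Y(\eps x)-Y(\eps y)\big)\cdot\nabla V(x-y)\,|\alpha(x,y)|^2dx .
\]
Taylor's formula and $\int|\alpha(x,y)|^2dx\le\rho(y)$ give the momentum equation.

For $A=p^2/2$, the right side of \eqref{ehr} is $-\eps\av{\nabla U\cdot j}-2\im(V\star\alpha|p^2\alpha)$. By symmetry, $\alpha$ is continuous in $t$ with values in the $H^1$ space of periodic kernels in both variables. By \eqref{eqalpha}, it is $C^1$ with values in the dual space. Hence
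\[
\eps\frac d{dt}(\alpha|V\star\alpha)=4\im(V\star\alpha|Z_0)=2\im(V\star\alpha|p^2\alpha),
\]
because $(V\star\alpha|U\alpha)$ and $(V\star\alpha|(1-2\gamma)(V\star\alpha))$ are real. Adding the two identities gives the energy balance. \qed

\end{document}
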